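\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newcommand{\PP}{\mathbb P}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Theorem}
\theoremstyle{remark}
\newtheorem{rk}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{exam}[prop]{Example}
\newtheorem{defn}[prop]{Definition}

\begin{document}

\title{Rigidity of Schubert varieties in $G/P$}
\author{Claude}
\date{Autonomous unpublished manuscript}

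\begin{abstract}
Let $X_w$ be a Schubert variety, smooth or singular, in a complex rational homogeneous variety $G/P$ of any type. We give a necessary and sufficient condition on $w$ for every irreducible subvariety whose class is a multiple of $[X_w]$ to be a translate of $X_w$. We do the same for the class $[X_w]$ itself. Both conditions are read off from the action of $w$ on the roots.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex semisimple group with Borel subgroup $B$, and let $P\supset B$ be a parabolic subgroup. The classes of the Schubert varieties $X_w=\overline{BwP/P}$ are a basis of $H_*(G/P,\mathbb Z)$. We always take $w$ to be the \emph{longest} element of its coset. We call $X_w$ \emph{homologically rigid} if every subvariety of class $[X_w]$ is a $G$-translate of $X_w$. We call it \emph{Schur rigid} if this holds for every irreducible subvariety of class $m[X_w]$, $m\ge1$.

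After the work of Walters \cite{W}, Bryant \cite{B} and Hong \cite{Ho1}, Hong \cite{Ho2} proved the Schur rigidity of a large class of singular Schubert varieties in Grassmannians. For cominuscule $G/P$ the classification was completed by Robles--The \cite{RT}, Robles \cite{R} and Coskun--Robles \cite{CR}. Homological rigidity was studied in Grassmannians and orthogonal Grassmannians by Coskun \cite{C1,C2} and Liu \cite{L}. Liu--Sheshmani--Yau \cite{LSY1,LSY2} classify the rigid classes of both kinds in flag varieties of type $A$, and give criteria in types $B$ and $D$ and partial results in other types. For general $G$, smooth Schubert varieties are treated by Hong--Mok \cite{HM1,HM2} and Hong--Kwon \cite{HK} in Picard number one, and by Ding--Li \cite{DL}, under further hypotheses, in higher Picard number.

We solve both problems for all $G$, $P$ and $w$. Divide the simple roots into
$$A=\{\al : w^{-1}\al>0\},\qquad I=\{\be : w^{-1}\be<0\}.$$
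For a connected set $J$ of simple roots write $w=w_Jv$, where $w_J\in W_J$ and $v$ is the shortest element of $W_Jw$. We say that $w$ \emph{contains a pattern} if, for some $J$ and some numbering of $J$ as in \cite{Bo}, one line of the following table holds. Here $\mu=w_J^{-1}\si$, and $\mu<0$ means that $-\mu$ is a sum of positive roots. We regard $A_3$ also as $D_3$.

\begin{center}
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{|c|l|l|l|l|}\hline
 & $J$ & $A\cap J$ & $\si$ & condition\\ \hline
1 & $A_n$, $n\ge3$ & $\{\al_1,\al_n\}$ & $\al_1+\dots+\al_n$ & $\mu<0$\\
2 & $B_n$, $n\ge2$ & $\{\al_1\}$ or $\{\al_1,\al_n\}$ & $\ep_1$ & $\mu<0$ or $\mu=\al_n$\\
3 & $B_3$ & $\{\al_3\}$ & $\ep_1+\ep_2+\ep_3$ & $\mu<0$\\
4 & $C_n$, $n\ge3$ & $\{\al_1,\al_n\}$ & $\ep_1+\ep_n$ & $\mu<0$\\
5 & $C_n$, $n\ge3$ & $\{\al_1,\al_2\}$ & $\ep_1+\ep_2$ & $\mu<0$\\
6 & $C_n$, $n\ge3$ & $\{\al_2\}$ & $\ep_1+\ep_2$ & $\mu<0$ or $\mu=\al_1,\al_{n-1}$\\
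7 & $D_n$, $n\ge3$ & $\{\al_1\}$ & $2\ep_1$ & $\mu<0$\\
8 & $F_4$ & $\{\al_4\}$ & $\al_1+2\al_2+3\al_3+2\al_4$ & $\mu<0$ or $\mu=\al_3,\al_4$\\ \hline
9 & $G_2$ & \multicolumn{3}{l|}{$w_J$ is none of $1$, $s_1$, $s_2$, $s_2s_1$, $(s_1s_2)^3$}\\ \hline
\end{tabular}
\end{center}

\begin{main}
{\rm(1)} $X_w$ is homologically rigid if and only if $w$ contains no pattern.

{\rm(2)} $X_w$ is Schur rigid if and only if $w$ contains no pattern and
\begin{equation}\tag{R}
w^{-1}s_\be(\al)>0\quad\text{for all }\al\in A,\ \be\in I.
\end{equation}

{\rm(3)} Suppose that the simple factors of $G$ have types $A$, $C$, $D$ or $E$, and let $m\ge2$. Then $m[X_w]$ is the class of an irreducible subvariety if and only if {\rm(R)} fails.
\end{main}

For rigidity with respect to $\operatorname{Aut}_0(G/P)$, apply the theorem to that group.

The proof has two parts, and both use the space $M$ of sections of the normal sheaf of $X_w$. In the first we show that $M$ consists of infinitesimal translations unless $w$ contains a pattern, and we construct a deformation for each pattern (Section 3). In the second we intersect an irreducible subvariety of class $m[X_w]$, $m\ge2$, with moving opposite Schubert varieties. The monodromy of the $m$ points forces a highest weight vector of $M$ to vanish along a certain divisor, and (R) forbids this (Section 4).

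Some ideas come from earlier work. Lie algebra cohomology was applied to these questions in \cite{Ho1,RT}, and the reduction of homological rigidity to local deformations appears in \cite{HM1}. Our deformations extend the hyperplane sections and restriction varieties of \cite{C1,C2}, in the manner of Brion's degenerations of spherical orbit closures \cite{Br1}. Most weights in the table are spherical roots, which arise from a related tangent space computation in \cite{BC}.

\section{Normal sheaves}

\subsection{Schubert varieties and Levi subgroups}

If $ws_\al<w$, then $[X_w]\in H_*(G/B)$ pushes forward to zero along the $\PP^1$-fibration of $\al$. Hence every subvariety of class $m[X_w]$ is a union of its fibers. So we may assume that $P=B$.

Write $B=TU$. Let $C_w$ and $C^w$ be the orbits of the point $w$ under $B$ and the opposite Borel subgroup $B^-$, and put $X^w=\overline{C^w}$. Put $x=w^{-1}$. For a root $\de$ write $\de\succ0$ if $x\de>0$ and $\de\prec0$ otherwise. We use the same order to compare the vectors $\pm\ep_i$.

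An \emph{inversion} is a positive root $\de\prec0$. It is a \emph{cover} if $\ell(s_\de w)=\ell(w)-1$. The $X_{s_\de w}$, with $\de$ a cover, are the components of $X_w\setminus C_w$. An inversion $\de$ is a cover if $\de$ or $-x\de$ is simple. More generally, a count of inversions shows that if $\de$ is not a cover, then there are inversions $\eta,\eta'\ne\de$ with
\begin{equation}\label{cover}
\eta'=-s_\de\eta,\qquad\text{so that}\qquad \eta+\eta'=\pr{\eta}{\de}\de .
\end{equation}

The stabilizer of $X_w$ is the parabolic subgroup $Q\supset B$ whose Levi factor $L$ has simple roots $I$. Let $\fn$ be the nilradical of $\fq$ and $\Phi(\fn)$ its set of roots. Every positive root $\succ0$ lies in $\Phi(\fn)$. The sum of the coefficients at $A$ is called the \emph{degree}, and it gives a grading $\fn=\fg_1\oplus\fg_2\oplus\cdots$.

For a set $J$ of simple roots let $P_J\supset L_J$ be the standard parabolic subgroup and its Levi factor. Then $X_{w_J}\subset P_J/B$. On the roots of $L_J$, the elements $w$ and $w_J$ define the same order $\succ$.

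\begin{lem}\label{induce}
An irreducible $Y_J\subset P_J/B$ of class $m[X_{w_J}]$ gives an irreducible $Y\subset G/B$ of class $m[X_w]$. If $Y$ is a translate of $X_w$, then $Y_J$ is a translate of $X_{w_J}$.
\end{lem}

\begin{proof}
Pull $Y_J$ back to $P_J\times^BX_v$ and let $Y$ be its image in $G/B$. Since $P_J\times^BC_v$ maps isomorphically onto $P_JvB/B$, pull-back followed by push-forward sends $[Y_J]$ to $[Y]$ and $[X_{w_J}]$ to $[X_w]$.

The radical of $P_J$ stabilizes $Y$, so if $Y=gX_w$ it fixes $gQ\in G/Q$. Then $P_JgQ=L_JgQ$ is a closed orbit, because the connected center of $L_J$ fixes $gQ$. This orbit contains the $B$-fixed point. So we can take $g\in P_J$, and $Y_J=gX_{w_J}$.
\end{proof}

\subsection{Primitive sections}

Let $M=\operatorname{Hom}(\mathcal I_{X_w},\mathcal O_{X_w})$. Since $X_w$ is normal, $M$ is the space of sections of the normal bundle $\CN$ over the smooth locus. This locus contains $C_w$ and $C_{s_\de w}$ for all covers $\de$. The finite-dimensional $Q$-module $M$ contains $\fg/\fq\simeq\fn^*$.

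Let $e_\eta,f_\eta$ be root vectors of weights $\eta,-\eta$, for $\eta>0$, and regard $f_\eta$ also as a section of $\CN$. The $f_\eta$ with $\eta\succ0$ give a basis of $\CN_w$. At $u=s_\de w$, for a cover $\de$, the $f_\eta$ with $\eta\ne\de$ and $s_\de\eta\succ0$ give a basis of $\CN_u$. In both cases the remaining $f_\eta$ vanish at the point. Restriction to $C_w$ shows that each weight of $M$ is $-\si$ for a nonempty sum $\si$ of positive roots.

\begin{defn}
A vector $\vp\in M$ of weight $-\si$ is \emph{primitive} if $\fu\vp\subset\fg/\fq$. It is \emph{normalized} if moreover $\vp(w)=0$. A positive root $\de$ is \emph{active} if $e_\de\vp\ne0$. In that case $\si-\de\in\Phi(\fn)$ and $e_\de\vp$ is a multiple of $f_{\si-\de}$.
\end{defn}

A primitive vector is already normalized unless $\si$ is a root. In that case it can be normalized by adding a multiple of $f_\si$.

\begin{lem}\label{pole}
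Let $\vp$ be normalized, and let $\de$ be a positive root such that $\si-\de$ is a root $\succ0$. Then $\de$ is inactive in each of the following cases:

{\rm(1)} $\de\succ0$;

{\rm(2)} $\de$ is a cover and the top of the $\de$-string through $\si-\de$ is $\succ0$.
\end{lem}

\begin{proof}
(1) The root group of $\de$ fixes $w$. So $e_\de\vp$ vanishes at $w$, while $f_{\si-\de}$ does not.

(2) As $\de\prec0$, the whole string is $\succ0$, and $s_\de$ permutes it. Hence the $f_{\si-k\de}$ with $k\ge1$ and $\si-k\de$ a positive root are part of a frame of $\CN$ at $u=s_\de w$. The section $\exp(te_\de)\vp$ vanishes at $y_t=\exp(te_\de)w$, so
$$\vp(y_t)=-\sum_{k\ge1}\frac{t^k}{k!}\,(e_\de^k\vp)(y_t).$$
As $t\to\infty$, $y_t$ tends to $u$, where $\vp$ is regular. This forces $e_\de\vp=0$.
\end{proof}

\subsection{Invariant sections}

\begin{prop}\label{inv}
Assume that $G$ has no factor $G_2$. Let $0\ne\psi\in M$ be $U$-invariant of weight $-\ga$. Then either $\ga\in A$ and $\psi\in\BC f_\ga$, or the support of $\ga$ has type $B_k$, $k\ge2$, and
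$$\ga=\ep_1,\qquad \al_1\succ0,\qquad \ep_j\prec0\ \ (2\le j\le k),\qquad \ep_1+\ep_k\prec0 .$$
In the second case $w$ contains a pattern.
\end{prop}

\begin{proof}
We have $\psi(w)\ne0$, so $\ga$ is a positive root $\succ0$. Scale $\psi$ so that $\vp=f_\ga-\psi$ is normalized. If $\ga$ is simple, then $\vp$ is $U$-invariant and hence zero. Assume that $\ga$ is not simple.

Every $\de$ with $\ga-\de\in\Phi(\fn)$ is active. By Lemma \ref{pole}, in each decomposition of $\ga$ into two positive roots exactly one summand $\de$ is an inversion. Moreover, if $\de$ is a cover, then $\ga+\de$ is a root $\prec0$, and $\ga,\de$ are orthogonal short roots. So the set
$$D=\{\text{inversions }\de:\ \ga-\de\text{ is a positive root},\ (\ga,\de)>0\}$$
contains no cover. We claim that it is empty.

Suppose that $\ga$ is long, which includes the simply laced case. Take $\de\in D$ of least height and $\eta,\eta'$ as in \eqref{cover}, so that $\eta+\eta'$ is $\de$ or $2\de$. We have $\pr{\de}{\ga}=1$ and $\pr{\eta}{\ga},\pr{\eta'}{\ga}\le1$. Hence one of $\eta,\eta'$ has smaller height than $\de$ and pairs with $\ga^\vee$ to $1$. It lies in $D$, a contradiction.

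Suppose that $\ga$ is short. Take $\de\in D$ with $\de^\vee$ of least height. Now $\eta^\vee+\eta'^\vee$ is $\de^\vee$ or $2\de^\vee$, so in the same way we may assume that $\pr{\ga}{\eta}=1$ and that $\eta^\vee$ has smaller height than $\de^\vee$. Since $\eta\notin D$, the root $\ga-\eta$ is negative. This excludes $\eta+\eta'=\de$. So $\eta+\eta'=2\de$, the root $\de$ is short, and $(\ga,\eta')=0$. Put $\zeta=\de-\eta'$. Then
$$\zeta=(\eta-\ga)+(\ga-\de),\qquad \ga-\zeta=\eta'+(\ga-\de)$$
are positive short roots, and both have positive inner product with $\ga$. Both are lower than $\de$, by $\eta'$ and $\eta-\ga$ respectively. One of them lies in $D$, again a contradiction.

Since $D$ is empty, $\ga$ is short and is not a sum of two positive short roots. This excludes a simply laced support. It excludes support $C_k$, $k\ge3$, because $\ep_1+\ep_i=(\ep_1-\ep_j)+(\ep_j+\ep_i)$ for $j\ne1,i$. It excludes support $F_4$, because the short roots of full support are, in terms of their coefficients,
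\begin{gather*}
1111=1110+0001,\quad 1121=1111+0010,\quad 1221=1111+0110,\\
1231=1221+0010,\quad 1232=1231+0001.
\end{gather*}
So the support is $B_k$ and $\ga=\ep_1$. In $\ep_1=(\ep_1-\ep_j)+\ep_j$ the inversion must be $\ep_j$. The simple root $\ep_k$ is a cover, so $\ep_1+\ep_k\prec0$.

Let $\al_i$ be the last element of $A$ in the support, so that $i<k$. If $i>1$, then $\{\al_i,\dots,\al_k\}$ is in line 2 with $\mu<0$. If $i=1$, then $\ep_2\prec\dots\prec\ep_k\prec-\ep_1\prec0$, which is line 2 with $\mu=\al_k$.
\end{proof}

\section{Homological rigidity}

\subsection{Construction of deformations}

\begin{exam}\label{ex}
In $OG(2,8)$, the isotropic planes orthogonal to a fixed isotropic vector form a Schubert variety. It is in line 7, with $\mu=-2\ep_3$. If the vector moves off the quadric $Q^6\subset\PP^7$, the Schubert variety deforms to $OG(2,7)$.
\end{exam}

\begin{prop}\label{deform}
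If $w$ contains a pattern, then $X_w$ is not homologically rigid.
\end{prop}

As in the example, we enlarge the space $G/Q$ of translates of $X_w$. Put $z=xQ\in G/Q$ and $X'=\overline{Bz}$.

\begin{lem}\label{enlarge}
Let $Z$ be a smooth projective $G$-variety with a unique $B$-fixed point and with closed orbit $Z_0=G/Q\ne Z$. Assume that $\operatorname{Pic}(Z)_\BQ\to\operatorname{Pic}(Z_0)_\BQ$ is injective. Let $Y'\subset Z$ be irreducible and $B$-stable, with $Y'\cap Z_0=X'$ as sets. If $Y'$ is smooth and transversal to $Z_0$ at $z$, then $X_w$ is not homologically rigid.
\end{lem}

\begin{proof}
Consider $\{(gB,p):p\in gY'\}\to Z$. Its fiber over the base point of $Z_0$ is $X_w$. By transversality this fiber is generically reduced and has the expected dimension. Every nonempty closed $G$-stable subset of $Z$ contains $Z_0$, so all fibers have this dimension. As $Z$ is smooth, we obtain an equivariant morphism from $Z$ to the Chow variety of cycles of class $[X_w]$ (\cite{Kol}, I.3).

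If all these cycles were translates of $X_w$, we would have a retraction $r:Z\to Z_0$. For an ample class $H$ on $Z$, injectivity gives $r^*(H|_{Z_0})=H$. So $r$ would be finite, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{deform}]
By Lemma \ref{induce} we may assume that $J$ is the whole diagram. In lines 1--8 we use the following varieties $Z$.

In lines 1 and 4, $Z$ is $\PP^n\times(\PP^n)^*$ and $\PP^{2n-1}\times LG(n,2n)$. In lines 3 and 7, it is $\PP^7$ and $\PP^{2n-1}$, and $Z_0$ is a quadric. In line 2 with $A=\{\al_1\}$ and in lines 6 and 8, it is the quadric $Q^{2n}$, the Grassmannian $Gr(2,2n)$ and the Cayley plane. These three are minuscule varieties of $G'=Spin_{2n+2}$, $SL_{2n}$, $E_6$, and $Z_0$ is a hyperplane section. In line 2 with $A=\{\al_1,\al_n\}$, $Z$ consists of the pairs $(\ell,F)$, where $F$ runs over one family of maximal isotropic subspaces of $\BC^{2n+2}$ and $\ell\subset F$ is a line. In line 5, $Z=Fl(1,2;2n)$. In these last two cases $Z_0$ is the preimage of the hyperplane section of $Q^{2n}$ or $Gr(2,2n)$.

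Each $Z$ satisfies the hypotheses of Lemma \ref{enlarge}. Where $G'$ occurs, the $B$-fixed point is unique because $B$ contains a regular unipotent element of $G'$. We use Deodhar's criterion \cite{D}: a Schubert variety in $G/Q$ is the intersection of the preimages of its images in the varieties $G/P^\al$, where $\al\in A$ and $P^\al$ is the corresponding maximal parabolic subgroup.

\smallskip
{\bf Case 1: $\mu<0$.} The normal space of $Z_0$ at $z$ has the single weight $-\mu$, except in line 4. There its weights are $-x(\ep_1+\ep_j)$, $1\le j\le n$. They are positive roots, since $\ep_2\prec\dots\prec\ep_n$ and $\ep_1\prec0$. Let $Y'$ be the closure of the attracting cell of $z$ for the cocharacter $2\rho^\vee$. It is $B$-stable, and it is smooth and transversal to $Z_0$ at $z$.

If $A=\{\al\}$, then $Y'\cap Z_0$ is a union of Schubert varieties of dimension $\dim X'$. Consider the weights of the $T$-fixed points of $G/P^\al$ in the fundamental representation. Those of the points of $Y'$ other than $z$ have greater height than that of $z$. Here $\omega_\al$ is minuscule or is the highest short root, so greater height means smaller dimension. Hence $Y'\cap Z_0=X'$. If $A$ has two elements, project to the two factors. For each factor the projection of $Y'$ meets $G/P^\al$ only in the image of $X'$, either trivially or by what we just proved. Deodhar's criterion gives $Y'\cap Z_0=X'$.

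\smallskip
{\bf Case 2: $\mu$ is simple.} Suppose first that $A=\{\al\}$. Let $B'\supset B$ be the Borel subgroup of $G'$. There is a weight $z'$ of the minuscule representation which restricts to zero on $T$ and which covers only $z$ in the Bruhat order of $Z$. In line 2 either zero weight will do. In line 6 take $\ep_1-\ep_1$ or $\ep_n-\ep_n$ in $\bigwedge^2\BC^{2n}$. In line 8 there are three zero weights, each of which covers a weight restricting to $\al_3$ or $\al_4$. Each of these two weights is covered by exactly two zero weights, so each has one to itself.

Put $Y'=\overline{B'z'}$. Then $\dim Y'=\dim X'+1$, and the height argument gives $Y'\cap Z_0=X'$. By normality $Y'$ is smooth at $z$. It contains the line from $z$ to $z'$, which is transversal to the hyperplane.

In line 2 with $A=\{\al_1,\al_n\}$ we have $z=(\ell,F)$, where $\ell$ has weight $\ep_n$. Let $\ell'\subset F$ be the line of weight zero and put $Y'=\overline{B'(\ell',F)}$. Deodhar's criterion and the previous case give $Y'\cap Z_0\subset X'$. The lines in $\ell+\ell'$ give a curve in $Y'$ through $z$ transversal to $Z_0$, and we conclude as before.

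\smallskip
{\bf Case 3: line 9.} The four elements of length $2,3,4,5$ ending in $s_2$ give the preimages of the Schubert varieties of dimension $1,2,3,4$ in $Q^5=G/P^{\al_1}$. Their $G$-translates form $5$-dimensional families. The lines, the planes and the linear sections of $Q^5$ of codimension two and one form larger families. So these four are not rigid.

The other three elements are $w=w's_1$, where $w'$ is one of the first three. Let $Y$ be a subvariety of class $[X_{w'}]$ which is not a translate of $X_{w'}$. The union of the $\al_1$-lines that meet $Y$ has class $[X_w]$. Suppose that it equals $X_w$, after a translation. The $\al_2$-lines contained in $X_w$ sweep out a proper closed $B$-stable subset of $X_w$, which contains the divisor $Y$. So $Y$ is $B$-stable, a contradiction.
\end{proof}

\subsection{Invariant forms}

The converse rests on the following.

\begin{prop}\label{equal}
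If $w$ contains no pattern, then $M=\fg/\fq$.
\end{prop}

Suppose that $M\ne\fg/\fq$. A $B$-stable line in the quotient lifts to a primitive vector $\vp\notin\fg/\fq$ which is a highest weight vector for $L$. Let $-\si$ be its weight.

We may assume that $\si$ has full support. Indeed, let $J$ be its support and $S$ the connected center of $L_J$. The orbit $L_JvB/B\simeq P_J/B$ is a component of $(G/B)^S$ and meets $X_w$ in $X_{w_J}$. The cells of $X_{w_J}$ of codimension at most one lie in the smooth locus of $X_w$, and there $\CN^S$ is the normal bundle of $X_{w_J}$. So restriction maps $M^S$ equivariantly to the corresponding module for $w_J$. This map is injective. For the unipotent radical of $P_J$ kills $M^S$ by weight, so a nonzero kernel would contain a $U$-invariant section vanishing at $w$. Thus we can replace $G$ by $L_J$. Now $G$ is simple, since for a product $M$ is the direct sum of the modules of the factors.

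In rank at most two, let $w$ contain no pattern. Then $X_w$ is a fiber of $G/B\to G/Q$, or it is the preimage of a line in $\PP^2$, a line in $Q^3$, a plane in $\PP^3$, or a line in the adjoint variety of $G_2$. The first case is clear. In the others $\dim M$ is $2,3,3,5$, which is $\dim G/Q$. So we assume that the rank is at least three.

Define bilinear forms on $\fn$ by
$$c(e,e')=\langle e\vp,e'\rangle,\qquad b(e,e')=c(e,e')+c(e',e).$$
They satisfy
\begin{equation}\label{coc}
c([e,e'],e'')=c(e,[e',e''])-c(e',[e,e'']).
\end{equation}
It follows that $b$ is $\fn$-invariant, and hence $U$-invariant. Adding a multiple of $f_\si$ to $\vp$ changes $c$ by a coboundary and does not change $b$.

If $b=0$, then \eqref{coc} says that $c$ is a $2$-cocycle. By Kostant's theorem \cite{Ko}, the highest weights of the $L$-module $H^2(\fn)$ have the form $-(\al+s_\al\be)$ with $\al,\be$ simple. So $c$ is a coboundary. Then either $c=0$ and $\vp$ is $U$-invariant, or $\vp-tf_\si$ is $\fn$-invariant for some $t\ne0$. In the latter case $f_\si$ is a highest weight vector for $L$, because the coboundary map is injective in degrees $\ge2$. So $\vp-tf_\si$ is $U$-invariant. In both cases $w$ contains a pattern, by Proposition \ref{inv}.

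From now on $b\ne0$. Put $\Sigma=\{\de\in\Phi(\fn): b(e_\de,e_{\si-\de})\ne0\}$.

\begin{lem}\label{list}
One of the following holds.

{\rm(a)} $G$ has type $A_n$, $B_n$, $C_n$ or $F_4$, with $A=\{\al_1,\al_n\}$ and $\si=\al_1+\dots+\al_n$.

{\rm(b)} $G$ has type $B_n$ or $D_n$, with $A=\{\al_1\}$ and $\si=2\ep_1$; or type $B_3$, with $A=\{\al_3\}$ and $\si=\ep_1+\ep_2+\ep_3$; or type $B_3$, with $A=\{\al_2\}$ and $\si=\ep_1+\ep_2-\ep_3$.

{\rm(c)} $\si$ is the highest short root, and $G$ has type $C_n$ with $A=\{\al_2\}$ or $\{\al_1,\al_2\}$, or type $F_4$ with $A=\{\al_4\}$.
\end{lem}

\begin{proof}
The set $\Sigma$ is stable under $\de\mapsto\si-\de$. By the invariance of $b$, it contains with each $\de$ all smaller roots of $\Phi(\fn)$. Since $\si$ has full support, it follows that $A\subset\Sigma$. We obtain three rules.

(i) For $\al\in A$, the weight $\ga=\si-\al$ lies in $\Phi(\fn)$. Every $\de\le\ga$ in $\Phi(\fn)$ lies in $\Sigma$, so $\si-\de$ is a root. In particular, if $\be$ is simple and $\ga-\be\in\Phi(\fn)$, then $\be$ is adjacent to $\al$.

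(ii) $\pr{\si}{\be}\le0$ for $\be\in I$, because $\vp$ is a highest weight vector for $L$.

(iii) If $A=\{\al\}$ and $\si$ is a root, then $\si-\be$ is a root for some $\be\in I$. Otherwise some $\vp-tf_\si$ would be killed by all simple root vectors, and $b$ would vanish.

\smallskip
{\it Types $A$, $D$, $E$.} Let roots have square length $2$. If $\si$ has degree $\ge3$, write a root $\si-\al$ as $\de_1+\de_2$ with $\de_i\in\Phi(\fn)$. The form $b([e,e'],e'')$ is alternating and is nonzero on $e_{\de_1},e_{\de_2},e_\al$. So all pairwise sums of these three roots are roots, which gives $(\si,\si)=0$. Hence
$$\si=\al+\al'+\sum_{\be\in I}k_\be\be,\qquad A=\{\al,\al'\},\quad k_\be>0.$$
By (i), $(\si,\si)=2(\si,\al)=2(\si,\al')$. Therefore $\sum k_\be(\si,\be)=0$, and $\si\perp I$ by (ii).

If $\al\ne\al'$, then $(\al,\si-\al)=-1$ by connectedness. So $\si$ is the highest root and is non-orthogonal to two simple roots, which means type $A_n$. If $\al=\al'$, then $\si=k\omega_\al$ with $(\omega_\al,\omega_\al)=2/k$. Rule (iii) excludes $k=1$, and $(\omega_\al,\omega_\al)\ge3/4$ in rank $\ge3$. So $(\omega_\al,\omega_\al)=1$, which is the case of $D_n$ in (b).

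\smallskip
In types $B_n$ and $C_n$, let $\al=\al_k$ be the first element of $A$. By (ii) the coordinates of $\si$ satisfy $1\le\si_1\le\dots\le\si_k$. Since $\ga=\si-\al_k$ is a root, $k\le3$, and $k=3$ implies $\ga=\ep_1+\ep_2$.

{\it Type $B_n$.} For $k=3$, rule (i) with $\de=\ep_3$ gives $n=3$, which is in (b). For $k=2$, $\ga$ is $\ep_1$ or $\ep_1+\ep_j$. Rule (i) with $\be=\al_n$ or $\al_j$ gives $n=3$ or $j=3$ respectively. The first is in (b). The second gives $\si=\ep_1+\ep_2$ and $A=\{\al_2\}$, against (iii). For $k=1$, $\ga$ is $\ep_1$, $\ep_1+\ep_j$, $\ep_2$ or $\ep_2+\ep_j$. The first is excluded by $\be=\al_n$. In the second, $\be=\al_j$ gives $j=2$, which is in (b). The third is in (a). In the fourth, $j\ge3$ and $A=\{\al_1,\al_j\}$, and $\be=\al_j$ excludes it.

{\it Type $C_n$.} The case $k=3$ is excluded by $\be=\al_1$. For $k=2$, rule (ii) gives $\ga=\ep_1+\ep_j$ with $j\ge2$. Then $\be=\al_j$ gives $j=3$, which is in (c). For $k=1$, $\ga$ is $\ep_1+\ep_j$ with $j\ge1$ or $\ep_2+\ep_j$ with $j\ge2$. In the first case $\be=\al_j$ gives $j=2$, so $\si=2\ep_1$ and $A=\{\al_1\}$, against (iii). In the second case $A=\{\al_1,\al_j\}$, and $\be=\al_j$ gives $j=2$ or $j=n$. These are in (c) and (a).

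\smallskip
{\it Type $F_4$.} If no $\si-\al$, $\al\in A$, has full support, then $A=\{\al_1,\al_4\}$ and $\si$ is $1111$ or $1121$. Rule (ii) excludes the latter. Otherwise some $\ga=\si-\al$ is in the following list, where the subscripts name the simple roots that can be subtracted:
\begin{gather*}
1111_{14},\quad 1121_{134},\quad 1122_{14},\quad 1221_{24},\quad 1222_{24},\\
1231_{3},\quad 1232_{34},\quad 1242_{3},\quad 1342_{2},\quad 2342_{1}.
\end{gather*}
Rule (i) leaves $\si=2342$ for $\al_1$; $\si=1331,1342,2442$ for $\al_2$; $\si=1231,1232,1352$ for $\al_3$; and $\si=1232,1243$ for $\al_4$. Rule (iii) excludes $2342$, $1342$ and $1231$. Rule (i) with $\de=1111$ excludes $1331$, $2442$, $1352$ and $1243$. For $\si=1232$, the root $\de=1220$ shows that $\al_3\notin A$.
\end{proof}

\subsection{Proof of the equality $M=\fg/\fq$}

\begin{proof}[Proof of Proposition \ref{equal}]
We find a pattern in each case of Lemma \ref{list}. Normalize $\vp$. For $\de\in\Sigma$, one of $\de$ and $\si-\de$ is active. So Lemma \ref{pole}(1) gives
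\begin{equation}\label{one}
\de\prec0\quad\text{or}\quad\si-\de\prec0\qquad(\de\in\Sigma).
\end{equation}

{\bf Case (a).} Put $\de_j=\al_1+\dots+\al_j$ and $\de_j'=\si-\de_j$ for $1\le j<n$. These lie in $\Sigma$. In type $F_4$, \eqref{one} gives $\de_3\prec0$, so $\{\al_1,\al_2,\al_3\}$ is in line 2. In the other types, $\si\prec0$ is line 1, 2 or 4. So assume that $\si\succ0$.

Exactly one of $\de_j,\de_j'$ is an inversion. Since $\al_2,\dots,\al_{n-1}\prec0$, there is a $p$ with $2\le p\le n-1$ such that $\de_j\prec0$ for $j\ge p$ and $\de_j'\prec0$ for $j<p$. Both $f_\si$ and $\vp$ are highest weight vectors for $L$. Bracketing with $e_{\al_2},\dots,e_{\al_{n-1}}$ shows that the $\de_j$ are all active or all inactive, and likewise the $\de_j'$. One of the two families is active.

By \eqref{cover}, $\de_p$ is a cover, and in types $A$ and $C$ so is $\de_{p-1}'$. By Lemma \ref{pole}(2), such a cover $\de$ is inactive unless $\si+\de$ is a root. In type $A$ this is a contradiction. In type $C$ it forces $p=n-1$. Then $\al_{n-1}+\al_n\prec0$, and $\{\al_n,\al_{n-1}\}$ is in line 2.

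In type $B$, the root $\de_p$ is inactive, so $\de_{p-1}'=\ep_p$ is active. We have
$$\ep_2\prec\dots\prec\ep_p\prec0\prec\ep_1\prec\ep_{p+1}\prec\dots\prec\ep_n .$$
If $\ep_1+\ep_p\succ0$, then $x\ep_p=-\ep_n$. So $\ep_p$ is a cover, against Lemma \ref{pole}(2). Hence $x\ep_1=\ep_n$, which is line 2.

\smallskip
{\bf Case (b).} Here $\si$ is not a root, so normalization does not change $\vp$. In type $B_n$ with $\si=2\ep_1$, \eqref{one} gives $\ep_1\prec0$, which is line 2.

Let $\si=\ep_1+\ep_2-\ep_3$. The root $\al_2$ is active, and hence so is $\de=\al_1+\al_2$. This root is either $\succ0$ or a cover. By Lemma \ref{pole}, $\si-\de=\ep_2\prec0$. So $\{\al_2,\al_3\}$ is in line 2.

In the two remaining cases $\si=2\omega$, with $\omega$ minuscule and orthogonal to $I$, and $c$ is $[L,L]$-invariant. All roots of $\Phi(\fn)$ are active. For $D_n$ this holds because $\fn$ is irreducible. For $B_3$, $c(e,[e',e''])$ is a nonzero multiple of the determinant on $\fg_1\simeq\BC^3$, and \eqref{coc} shows that $c([e,e'],e'')$ is twice as large. By \eqref{one}, $x\omega\ne\omega$.

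Suppose that $\mu=x\si$ is not $<0$. Then there is a simple root $\be$ with $\pr{x\omega}{\be}=-1$ such that $\mu+\be$ is a positive root. For $D_n$ and $x\omega=\ep_k$ or $-\ep_n$, take $\be=\al_{k-1}$ or $\al_n$. For $B_3$ and $\mu$ with signs $(++-)$, $(+-+)$, $(-++)$, $(+--)$, take $\be=\al_3,\al_2,\al_1,\al_3$. Now $\de=-w\be\in\Phi(\fn)$ is a cover, and $\si-\de\succ0$ is the top of its string. This contradicts Lemma \ref{pole}(2). So we are in line 3 or 7.

\smallskip
{\bf Case (c).} If $\mu=x\si<0$, we are in line 5, 6 or 8. Assume that $\mu>0$. The set $\Sigma$ contains all short roots $\de$ with $\pr{\si}{\de}=1$. By \eqref{one}, $\mu$ is not a sum of two positive short roots. So $\mu$ is simple, or $\mu=\ep_{n-1}+\ep_n$ in $C_n$, or $\mu=0110,1110$ in $F_4$. Lemma \ref{pole}(2) gives:
\begin{equation}\label{kill}
\text{if $\be$ is simple and short and $\pr{\mu}{\be}=-1$, then $-w\be\in\Sigma$ is inactive.}
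\end{equation}

Suppose that $A$ has one element and that $\mu$ is not simple. Put $\be=\al_{n-1}$ in $C_n$ and $\be=\al_3$ in $F_4$. Then $\be\perp\mu$, and $\mu-\be$ is a positive root. So $\de=-w\be$ is a positive short root of $L$ and a cover, and the top of its string through $\si$ is $\si+\de\succ0$. Thus $\de$ is inactive. Write $\vp=\vp_0+tf_\si$, where $\vp_0$ is the section before normalization. It is $[L,L]$-invariant, and $[e_\de,f_\si]\ne0$, so $t=0$. Since $\fg_1$ is irreducible, all its roots are active. This contradicts \eqref{kill} for $\be=\al_{n-2}$ in $C_n$ and $\be=\al_4$ in $F_4$. This finishes type $F_4$.

In type $C_n$ with $\al_1\in A$, \eqref{one} gives $2\ep_2\prec0$, so again $\mu\ne\ep_{n-1}+\ep_n$. Thus in type $C_n$ we have $\mu=\al_i$ and $\{x\ep_1,x\ep_2\}=\{\ep_i,-\ep_{i+1}\}$ for some $i<n$. Put $\Sigma_r=\{\ep_r\pm\ep_j:j\ge3\}$ for $r=1,2$. As $\vp$ is $Sp_{2n-4}$-invariant, each $\Sigma_r$ is entirely active or entirely inactive. At least one is active. If $1<i<n-1$, then \eqref{kill} for $\be=\al_{i\pm1}$ makes both inactive. So $i=1$ or $n-1$, which is line 6 if $\al_1\in I$.

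Finally let $\al_1\in A$. Then $x\ep_2=-\ep_{i+1}$, and $\al_2\succ0$ forces $i=n-1$. By \eqref{kill} for $\al_{n-2}$, the set $\Sigma_1$ is inactive. The cover $2\ep_2=-w\al_n$ is inactive by Lemma \ref{pole}(2). On the span of the root spaces of $\Sigma_2$, the form $c(e,[e',e_{\al_1}])$ is $Sp_{2n-4}$-invariant and therefore skew. By \eqref{coc},
$$2c(e,[e',e_{\al_1}])=c([e,e'],e_{\al_1})=0 .$$
So $\Sigma_2$ is inactive as well, a contradiction.
\end{proof}

\begin{thm}\label{hom}
The following are equivalent: $X_w$ is homologically rigid; $w$ contains no pattern; $M=\fg/\fq$.
\end{thm}

\begin{proof}
By Propositions \ref{deform} and \ref{equal}, it remains to deduce rigidity from $M=\fg/\fq$. The space $M$ is the tangent space of the Hilbert scheme at $X_w$. So the closed orbit $G/Q$ of $X_w$ is also open in that scheme. A subvariety whose class is a multiplicity-free sum of Schubert classes has a flat degeneration to a reduced union of Schubert varieties (\cite{Br2}, Theorem 1). Hence every subvariety of class $[X_w]$ lies in the connected component of $X_w$, which is the orbit.
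\end{proof}

\section{Schur rigidity}

\subsection{Monodromy of the intersection points}

\begin{prop}\label{mono}
Suppose that an irreducible subvariety $Y$ has class $m[X_w]$ with $m\ge2$. Then $M$ contains a nonzero $U$-invariant weight vector which vanishes along $X_{s_\be w}$ for some $\be\in I$.
\end{prop}

By Kleiman's theorem \cite{Kl}, for $gB^-$ in a dense open set $\Omega\subset G/B^-$, the varieties $Y$ and $gX^w$ meet transversally in $m$ points of $gC^w$. These points form an unramified covering of $\Omega$. It is connected, because $\{(gB^-,y):y\in Y\cap gX^w\}$ is a bundle over $Y$ with irreducible fiber.

Choose a cocharacter $\lambda$ for which the numbers $|\eta|=\langle\eta,\lambda\rangle$, $\eta>0$, are positive and distinct. Write the points of $C^w$ as $\prod\exp(z_\eta f_\eta)w$, the product being over the positive roots $\eta\succ0$. Two points have the same coordinates $z_\eta$ for $|\eta|\le a$ exactly when they lie in one orbit of the normal subgroup of $B^-$ generated by the root groups of the $-\eta$ with $|\eta|>a$. This relation is algebraic and $B^-$-invariant. After shrinking $\Omega$, it therefore partitions the fibers of the covering into blocks which are permuted by the monodromy. Let $a=|\ga|$ be the least value for which there is more than one block.

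Translate $Y$ so that the base point of $G/B^-$ is general. Write $Y\cap X^w=\{p_1,\dots,p_m\}$ and $\kappa_i=z_\ga(p_i)$. The blocks are the level sets of $i\mapsto\kappa_i$.

Put $\tau_t=\lambda(t)^{-1}$ and $U'=U\cap wU^-w^{-1}$. The map $(h,y)\mapsto hy$ is an open embedding of $U'\times C^w$ in $G/B$, which takes $U'\times\{w\}$ to $C_w$. For $g\in G$ near $1$, let $y_i(g)$ be the point of $g^{-1}Y\cap C^w$ near $p_i$. For $g\in U$, the variety $g^{-1}\tau_tY$ contains the graph of
\begin{equation}\label{graph}
h\longmapsto\tau_t\,y_i(\tau_t^{-1}gh\tau_t).
\end{equation}
On bounded subsets of $U'$ this is defined for small $t$ and holomorphic at $t=0$, where the graph is $C_w$. Call it $Y_i^t$ when $g=1$.

The functions $z_\eta\circ y_i$ with $|\eta|<a$ do not depend on $i$, and $\tau_t$ multiplies $z_\eta$ by $t^{|\eta|}$. Hence the deformations $Y_i^t$ and $Y_j^t$ of $C_w$ agree modulo $t^a$. Modulo $t^{a+1}$ they differ by the normal vector field
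\begin{equation}\label{lead}
t^a(\kappa_i-\kappa_j)\psi,\qquad\text{where }\psi(hw)=h\cdot f_\ga(w).
\end{equation}
The leading term of this difference is the same for every $g$ in \eqref{graph}. So $\psi$ is a $U$-invariant section of $\CN$ over $C_w$, of weight $-\ga$.

\begin{lem}\label{curve}
Let $\de$ be a cover, $u=s_\de w$ and $\Gamma=Y\cap X^u$. Then $\psi$ is regular along $X_u$. If $\psi$ does not vanish along $X_u$, then points $p_i,p_j$ with $\kappa_i\ne\kappa_j$ lie on different irreducible components of $\Gamma$.
\end{lem}

\begin{proof}
Since $[Y]=m[X_w]$ and $Y$ is in general position, $Y$ misses the boundary divisors of $X^u$ other than $X^w$. So $\Gamma$ is a complete curve, it is smooth at the $p_i$, and $\Gamma\setminus C^u=\{p_1,\dots,p_m\}$.

Use the root coordinates $(\xi,\nu_\eta)$ on $C^u$, where $\xi$ belongs to $f_\de$ and $\nu_\eta$ to $f_\eta$. The cell $C^u$ meets $X_w$ transversally in the $\xi$-axis. Along this axis the weight of $\psi$ gives
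$$\psi=\sum_\eta r_\eta\,\xi^{k_\eta}\,\partial/\partial\nu_\eta,\qquad \eta=\ga+k_\eta\de\ \text{ whenever }r_\eta\ne0.$$
By $U$-invariance, the order of $\psi$ along $X_u$ is the least $k_\eta$ with $r_\eta\ne0$.

The slice $\{\xi=1\}\subset C^u$ meets $Y_i^t$ in a unique point $q_i(t)$ near the axis. The point $\tau_t^{-1}q_i(t)$ lies on $\Gamma$, has $\xi=t^{-|\de|}$, and tends to $p_i$ as $t\to0$. By uniqueness it depends only on $t^{|\de|}$. So $\xi$ has a simple pole at each $p_i$, and $\xi:\Gamma\cap C^u\to\BC$ is finite of degree $m$. Let $\nu_{\eta,i}(\xi)$ be the branch of $\nu_\eta$ at $p_i$. Applying \eqref{lead} in the slice and rescaling by $\tau_t^{-1}$, we get, for $r_\eta\ne0$,
\begin{equation}\label{asy}
\nu_{\eta,i}-\nu_{\eta,j}=\bigl((\kappa_i-\kappa_j)r_\eta+o(1)\bigr)\,\xi^{k_\eta}\qquad(\xi\to\infty).
\end{equation}

The elementary symmetric functions of these differences, over all pairs $(i,j)$, are polynomials in $\xi$. If $k_\eta\le0$ they are bounded, so all the differences are constant. For $k_\eta<0$ this contradicts \eqref{asy}, since the $\kappa_i$ are not all equal. Thus $\psi$ is regular along $X_u$.

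Suppose that $k_\eta=0$. The mean of the branches of $\nu_\eta$ is a polynomial in $\xi$. Subtracting it from $\nu_\eta$, we obtain a function which is constant on each irreducible component of $\Gamma$. Its value on the component through $p_i$ is $r_\eta(\kappa_i-\frac1m\sum_j\kappa_j)$. This proves the second statement.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
By Lemma \ref{curve} and the normality of $X_w$, we have $\psi\in M$. Suppose that $\psi$ vanishes along no $X_{s_\be w}$, $\be\in I$.

For a simple root $\be$, consider the line $P_\be^-/B^-$ through the base point, where $P_\be^-\supset B^-$ is the minimal parabolic subgroup. If $\be\in A$, then $P_\be^-$ stabilizes $X^w$, and the covering is trivial over this line. If $\be\in I$ and $u=s_\be w$, then $C^u\cup C^w=P_\be^-\times^{B^-}C^w$. So the covering over the line is an open part of the curve $\Gamma=Y\cap X^u$. By Lemma \ref{curve}, in both cases the monodromy along the line maps each block to itself.

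Every prime divisor in $G/B^-$ has positive degree on one of these lines. Since the base point is general, each divisorial component of the complement of $\Omega$ meets one of them transversally, at a smooth point of the complement. As $G/B^-$ is simply connected, the loops in these lines generate $\pi_1(\Omega)$ as a normal subgroup. So $\pi_1(\Omega)$ acts trivially on the set of blocks. But the covering is connected and there are at least two blocks, a contradiction.
\end{proof}

\subsection{Multiples of a Schubert class}

\begin{prop}\label{flex}
If {\rm(R)} fails, then $m[X_w]$ is the class of an irreducible subvariety for some $m\ge2$. If $G$ has no factor $G_2$, this holds for every $m\ge1$.
\end{prop}

\begin{proof}
Let (R) fail for $\al,\be$, and put $J=\{\al,\be\}$. Then $w_J$ has length at least two and is not the longest element of $W_J$. So $X_{w_J}$ is the preimage of a proper Schubert variety of positive dimension in a homogeneous variety of $L_J$ of Picard number one. The even Betti numbers of that variety are all one. Hence a general complete intersection of the same dimension and of large degree represents a higher multiple of the Schubert class.

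In types $A_2$ and $B_2$ the Schubert variety is a line in $\PP^2$, $\PP^3$ or $Q^3$, or a hyperplane section of $\PP^3$ or $Q^3$. Every multiple of these classes has an irreducible representative. Now apply Lemma \ref{induce}.
\end{proof}

The following completes the proof of the theorem in the introduction.

\begin{thm}\label{schur}
$X_w$ is Schur rigid if and only if $w$ contains no pattern and satisfies {\rm(R)}. If the simple factors of $G$ have types $A$, $C$, $D$ or $E$ and $m\ge2$, then $m[X_w]$ has an irreducible representative if and only if {\rm(R)} fails.
\end{thm}

\begin{proof}
In view of Theorem \ref{hom} and Proposition \ref{flex}, we may assume that (R) holds, and that either $w$ contains no pattern or $G$ has the stated types. We must show that no irreducible subvariety has class $m[X_w]$ with $m\ge2$. If one does, let $\psi$ and $\be$ be as in Proposition \ref{mono}.

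We claim that $\psi$ is a multiple of $f_\al$ for some $\al\in A$. If $w$ contains no pattern, then $M=\fg/\fq$, and these are its $U$-invariant weight vectors. For the stated types, the only other possibility in Proposition \ref{inv} has $k=2$. There $\al_1\in A$, $\al_2\in I$ and $s_{\al_2}(\al_1)=\ep_1+\ep_2\prec0$, against (R).

By (R) we have $s_\be(\al)\succ0$. So $f_\al$ is part of a basis of $\CN$ at $s_\be w$, and it does not vanish along $X_{s_\be w}$. This is a contradiction.
\end{proof}

\begin{rk}
Let a Schubert variety in $Gr(k,n)$ be given by $\dim(E\cap\BC^{j_i})\ge i$, and put $S=\{j_1<\dots<j_k\}$. Then $\al_j\in A$ exactly when $j\in S$ and $j+1\notin S$. Condition (R) says that for each such $j$ we have $j+2\notin S$, and also $j-1\in S$ if $j>1$. The only pattern that can occur is $D_3$, and it violates (R). So Schur rigidity is equivalent to (R). This is the criterion of \cite{RT,CR}, and it contains the theorem of \cite{Ho2}.
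\end{rk}

\begin{rk}
In a cominuscule variety, if a Schubert class is not Schur rigid, then all its positive multiples have irreducible representatives \cite{CR}. This fails in general. The class in Example \ref{ex} is not homologically rigid, but it satisfies (R). So none of its higher multiples has an irreducible representative. For types $B_n$ with $n\ge3$, $F_4$ and $G_2$, Theorem \ref{schur} decides Schur rigidity, but we have not determined in all cases which multiples of a non-rigid class have irreducible representatives.
\end{rk}

\end{document}
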